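\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{lem}{section}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Luzin's problem and Lipschitz homeomorphisms]{A short solution of
Luzin's problem, with a Lipschitz homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short and elementary proof of the theorem of Kozma and
Olevski\u{\i} that an absolutely continuous change of variable can make the
Fourier series of any continuous function converge uniformly. The change
of variable we construct is Lipschitz, which answers a question of theirs.
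\end{abstract}
\maketitle

\section{Introduction}

How regular can one take a change of variable that repairs the Fourier
series of a continuous function? That some change of variable does the
job has been known since the work of P\'al \cite{P14} and Bohr \cite{B35}.

\begin{thm}[P\'al--Bohr]
Every real $f\in C(\T)$ acquires a uniformly convergent Fourier series
after composition with a suitable homeomorphism $\phi$ of $\T$.
\end{thm}

The classical proof obtains $\phi$ from a conformal map. Real-variable
constructions were found by Saakyan \cite{S79} and by Kahane and Katznelson
\cite{KK83}, and the latter also covers complex $f$. All of these may
produce a singular $\phi$, and Luzin asked whether this can be avoided
(see \cite[chapter 4, \S 12]{B64}). Kozma and Olevski\u{\i}, who had earlier
studied the effect of a random change of variable \cite{KO98}, settled the
problem in \cite{KO22}.

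\begin{thm}[Kozma--Olevski\u{\i}]\label{thm:KO}
Let $f\in C(\T)$ be real and let $p<\infty$. Then $f\circ\phi$ has a
uniformly convergent Fourier series for some absolutely continuous
homeomorphism $\phi$ of $\T$ with $\phi'\in L^{p}$.
\end{thm}

Their proof, the only one we know of, is long. They asked, in \cite{KO22}
and again in the survey \cite{KO23}, whether $\phi$ can be made Lipschitz.
It can, and this stronger statement has a much simpler proof.

\begin{thm}\label{thm:main}
Let $f\in C(\T)$ be real or complex and let $L>1$. Then $f\circ\phi$ has a
uniformly convergent Fourier series for some homeomorphism $\phi$ of $\T$
which is Lipschitz with constant $L$.

Given $p<\infty$, one may also require $\phi^{-1}$ to be absolutely
continuous with $(\phi^{-1})'\in L^{p}$.
\end{thm}

A Lipschitz map is absolutely continuous and has a bounded derivative, so
the first clause contains theorem \ref{thm:KO}, with one $\phi$ for all $p$.
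We include the second clause because the homeomorphism of \cite{KO22} has
this property too.

There is not much room for further smoothness. By an example of Kahane and
Katznelson \cite[exemple 5]{KK83}, as stated in \cite{KO23}, one cannot in
general have $\phi\in C^{1+\varepsilon}$ with $\phi'(0)\ne0$. Let us also
note that the Fourier coefficients of our $f\circ\phi$ are
$O(|n|^{-1/20})$. We make no attempt to optimise this exponent. It cannot
exceed $\frac12$, since for some continuous $f$ no absolutely continuous
change of variable puts the coefficients in $l^{p}$ with $p<2$ \cite{O85}.

In \S\ref{sec:sketch} we describe the argument and what it owes to earlier
work. Sections \ref{sec:random} and \ref{sec:param} contain one estimate
each, for high and for low frequencies. They are combined in an induction
in \S\ref{sec:hier}, and theorem \ref{thm:main} is deduced in
\S\ref{sec:conv}. No result from the papers cited above is used in the proof.

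\section{A proof sketch}\label{sec:sketch}

Think of $\phi$ as a way of travelling along $[0,1]$ with speed at most $1$,
and do not fix the duration $T$ of the trip in advance. If $T$ comes out
close to $1$, rescaling time gives a homeomorphism with Lipschitz constant
close to $1$. We measure the quality of $g=f\circ\phi$ by a single number,
\[
E(g)=\int_{\mathbb{R}}|\widehat g(\lambda)|^{4}|\lambda|^{1/4}\,d\lambda .
\]
A scale-invariant bound for $E$, at all places and scales, easily gives
uniform convergence.

The construction goes from small scales to large ones. Cut $[0,1]$ into
$b$ equal parts, where $b$ is a large constant, and suppose that a good trip
has been found for each part. Make these trips one after the other, slowing
each down by an independent random factor in $[1,1+\epsilon]$. At
frequencies much larger than $1/\epsilon$ the $b$ contributions to
$\widehat g$ have random phases, and they cancel enough for the induction
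to close. For the remaining frequencies we take $\epsilon$ proportional to
a number $q$ which measures the variance of $g$ at the top few scales. Then
$g$ is too flat to have a large Fourier transform there. Finally, the time
lost in such a step is a small multiple of $q$. Variances at different
scales add up, so the total time lost is a small multiple of the variance
of $g$, which is at most $\|f\|_\infty^2$.

Several of these ideas come from \cite{KO22}. Kozma and Olevski\u{\i} also
subdivide the range of $\phi$ evenly and its domain at random, and they set
the local amount of randomness by a weighted sum of squares of Haar
coefficients of $f$. Our $q$ is modelled on theirs. The comparison of $q$
with the frequency appears in their lemma 6.4, which gives power decay for
the Fourier transform of the \emph{expectation} of $f\circ\phi$. A
construction by larger and larger random blocks appears in their lemma 4.1
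on choosing signs, which they trace to Kashin. Proving Fourier decay of a
random image through even moments is a classical method \cite{K85}, and our
lemma \ref{lem:high} is close to the argument of Ekstr\"om \cite{E16}, who
widens the gaps of a compact set at random.

The simplification has two sources. First, we choose the homeomorphism
itself block by block, controlling only $E$. This replaces the removal of
randomness in \cite{KO22}, together with the discrepancy lemma behind it.
Second, we only ever slow down, and we compute $q$ from the current
$f\circ\phi$ rather than from $f$. This replaces the John--Nirenberg
inequality by Pythagoras' theorem, and it is also why $\phi$ is Lipschitz.

\subsection*{Notation}
Throughout, $\T=\mathbb{R}/\mathbb{Z}$, $b=2^{16}$ and
$\eta\in(0,\frac12]$ is a fixed parameter. The letter $C$ stands for
constants which depend only on $\eta$. A function on an interval is extended
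by zero to $\mathbb{R}$, and
$\widehat g(\lambda)=\int g(x)e^{-i\lambda x}\,dx$. We call the number $E(g)$
defined above the \emph{energy} of $g$. It is invariant under translations,
and
\begin{equation}\label{eq:scaling}
E\big(g(\cdot/s)\big)=s^{11/4}E(g)\qquad\forall s>0 .
\end{equation}

\section{Random stretching}\label{sec:random}

Let $[0,T]$ be divided into consecutive intervals $J_1,\dotsc,J_b$ and let
$t=(t_1,\dotsc,t_b)\in[1,2]^b$. Denote by $\sigma_t$ the continuous function
on $[0,T]$ which vanishes at $0$ and has slope $t_j$ on $J_j$. For a
function $g$ on $[0,T]$ put
\[
g^{t}\coloneqq g\circ\sigma_t^{-1}.
\]
Thus $g^t$ is obtained by stretching the $j^{\text{th}}$ piece of $g$ by the
factor $t_j$ and laying the pieces end to end again.

\begin{lem}\label{lem:high}
Let $g$ be bounded and measurable, and assume that $|J_j|\ge1/b$ and
$E(g\one_{J_j})\le A$ for all $j$. Then for every $\epsilon\in[0,1]$ there
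is a $t\in[1,1+\epsilon]^b$ such that
\[
\int_{\epsilon|\lambda|>2b^3}|\widehat{g^t}(\lambda)|^4|\lambda|^{1/4}
\,d\lambda\le2^{8}b^{2}A .
\]
\end{lem}

\begin{proof}
If $\epsilon=0$ the domain of integration is empty. Otherwise take the $t_j$
independent and uniform in $[1,1+\epsilon]$. Let $g_j$ be $g\one_{J_j}$,
translated so that $J_j$ starts at $0$. Then
\[
\widehat{g^t}(\lambda)=\sum_{j=1}^b a_j(\lambda)e^{-i\lambda x_j},\qquad
a_j(\lambda)\coloneqq t_j\widehat{g_j}(t_j\lambda),\qquad
x_j\coloneqq\sum_{l<j}t_l|J_l|,
\]
and therefore
\begin{equation}\label{eq:expand}
|\widehat{g^t}(\lambda)|^4=\sum_{j_1,j_2,j_3,j_4}
a_{j_1}a_{j_2}\overline{a_{j_3}a_{j_4}}\,
e^{-i\lambda(x_{j_1}+x_{j_2}-x_{j_3}-x_{j_4})}.
\end{equation}
By H\"older's inequality and (\ref{eq:scaling}), for every $t$ and every
quadruple of indices,
\begin{equation}\label{eq:holder}
\int_{\mathbb{R}}|a_{j_1}a_{j_2}a_{j_3}a_{j_4}|\,|\lambda|^{1/4}\,d\lambda
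\le2^{11/4}A\le8A .
\end{equation}

Call a quadruple \emph{paired} if it can be split into two pairs, with the
indices in each pair differing by at most $1$. There are at most
$3(3b)^2=27b^2$ paired quadruples. If a quadruple is not paired, sort it.
Either its first two entries or its last two have an integer $l$ strictly
between them. This $l$ is not one of the four indices, and it is smaller
than exactly three or exactly one of them. Since $a_j$ depends on $t$ only
through $t_j$, the variable $t_l$ enters the corresponding term of
(\ref{eq:expand}) only through a factor $e^{-i\lambda m|J_l|t_l}$ with $m$
an odd integer. When $\epsilon|\lambda|>2b^3$ we have
\[
\big|\mathbb{E}\,e^{-i\lambda m|J_l|t_l}\big|
\le\frac{2}{\epsilon|\lambda||J_l|}\le b^{-2},
\]
so by independence the expectation of this term has modulus at most
$b^{-2}\,\mathbb{E}|a_{j_1}a_{j_2}a_{j_3}a_{j_4}|$. By Fubini and
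(\ref{eq:holder}), the integral in the statement has expectation at most
$(27b^2+b^4\cdot b^{-2})\cdot8A\le2^8b^2A$. Some $t$ does at least as well
as the average.
\end{proof}

\section{A family of parametrisations}\label{sec:param}

\begin{defn*}
A \emph{parametrisation} of \emph{duration} $T$ is an increasing, piecewise
linear homeomorphism $\psi:[0,T]\to[0,1]$ with $\psi'\le1$. In particular
$T\ge1$. Its \emph{cells} of rank $k\ge0$ are the intervals
\[
\psi^{-1}\big([(j-1)b^{-k},jb^{-k}]\big),\qquad j=1,\dotsc,b^k .
\]
A cell of rank $k$ is the \emph{parent} of the $b$ cells of rank $k+1$
inside it. We say that $\psi$ is \emph{balanced} if $T\le2$ and
\[
\frac1{2b}\le\frac{|K|}{|K'|}\le\frac4b
\qquad\text{whenever $K'$ is the parent of $K$.}
\]
\end{defn*}

Since $4/b\le\frac1{16}$, the cells of rank $k$ of a balanced
parametrisation have length at most $16^{-k}T$.

Let $\psi$ be a parametrisation, let $f$ be a measurable function on $[0,1]$
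with $|f|\le1$, and put $g=f\circ\psi$. Let $P_kg$ be the function whose
value on each cell of rank $k$ is the average of $g$ over that cell, and let
\begin{equation}\label{eq:R}
R_k=R_k(f,\psi)\coloneqq\|g-P_kg\|_2^2
=\sum_{K\text{ of rank }k}\ \min_{c\in\mathbb{C}}\int_K|g-c|^2 .
\end{equation}
Then $T\ge R_0\ge R_1\ge\dotsb\ge0$. We will need two weighted sums,
\[
W(f,\psi)\coloneqq\sum_{k=0}^\infty2^{-k-1}R_k,\qquad
q(f,\psi)\coloneqq\sum_{k=0}^\infty2^{-k-1}(R_k-R_{k+1}).
\]
They satisfy
\begin{equation}\label{eq:qWT}
0\le q(f,\psi)\le W(f,\psi)\le T .
\end{equation}

From now on the intervals $J_j$ which we stretch are the cells of rank $1$.
For $t\in[1,2]^b$ the function $\psi^t$ is again a parametrisation, its cells
are the images under $\sigma_t$ of those of $\psi$, and $f\circ\psi^t=g^t$.
Since $\sigma_t'\ge1$, stretching does not decrease any of the integrals
$\int_K|g-c|^2$ in (\ref{eq:R}). Hence
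\begin{equation}\label{eq:monotone}
W(f,\psi^t)\ge W(f,\psi).
\end{equation}

\begin{lem}\label{lem:low}
Let $f$, $\psi$ and $g$ be as above and let $q=q(f,\psi)$. If
$t\in[1,2]^b$ and $\psi^t$ is balanced, then
\[
|\widehat{g^t}(\lambda)|\le\big(10+4\sqrt{q|\lambda|}\big)|\lambda|^{-1/3}
\qquad\text{for }|\lambda|>1 .
\]
\end{lem}

\begin{proof}
Note that both $\psi$ and $\psi^t$ have duration at most $2$. Choose $k\ge1$
with $2^{k-1}<|\lambda|^{1/3}\le2^k$ and write $g=u_1+u_2+u_3$, where
\[
u_1=P_0g,\qquad u_2=P_kg-P_0g,\qquad u_3=g-P_kg .
\]
The function $u_1^t$ is a constant of modulus at most $1$ on an interval, so
$|\widehat{u_1^t}(\lambda)|\le2/|\lambda|$. Next, Pythagoras' theorem and
the definition of $q$ give $\|u_2\|_2^2=R_0-R_k\le2^kq$. By Cauchy--Schwarz,
\[
|\widehat{u_2^t}(\lambda)|\le\|u_2^t\|_1\le2\|u_2\|_1
\le2\sqrt{2\cdot2^kq}\le4\sqrt q\,|\lambda|^{1/6}.
\]
Finally, $|u_3^t|\le2$, and $u_3^t$ has integral zero over each cell of
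rank $k$ of $\psi^t$, because $\sigma_t$ is affine on each cell of rank $k$
of $\psi$. On such a cell of $\psi^t$ the function $e^{-i\lambda x}$ differs
from a constant by at most $2\cdot16^{-k}|\lambda|$. Hence
\[
|\widehat{u_3^t}(\lambda)|\le2\cdot16^{-k}|\lambda|\cdot\|u_3^t\|_1
\le8|\lambda|^{-1/3}.
\]
Adding the three estimates proves the lemma.
\end{proof}

\section{A hierarchical construction}\label{sec:hier}

By a \emph{step function of order} $n$ we mean a function $f$ on $[0,1]$
with $|f|\le1$ which is constant on each interval $((j-1)b^{-n},jb^{-n})$.
Here is the main lemma. Its point is that $M$ does not depend on $n$.

\begin{lem}\label{lem:main}
There is an $M$, depending only on $\eta$, with the following property. For
every step function $f$, of any order, there is a balanced parametrisation
$\psi$ such that
\begin{enumerate}
\item\label{it:time} the duration of $\psi$ is at most $1+\eta W(f,\psi)$;
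\item\label{it:energy} $E\big((f\circ\psi)\one_K\big)\le M|K|^{11/4}$ for
every cell $K$.
\end{enumerate}
\end{lem}

Observe that by (\ref{eq:qWT}), clause (\ref{it:time}) alone implies that the
duration $T$ satisfies
\begin{equation}\label{eq:T}
T\le\frac1{1-\eta}\le2 .
\end{equation}

\begin{proof}
We use induction on the order $n$, and fix $M$ at the end. For $n=0$ the
identity will do, by (\ref{eq:scaling}), provided that $M$ is at least the
finite number $E(\one_{[0,1]})$.

Let $n\ge1$. The functions $f_j(y)\coloneqq f((j-1+y)/b)$, $j=1,\dotsc,b$,
are step functions of order $n-1$. Let $\psi_j$ be the parametrisations
given for them by the induction hypothesis, and let $T_j\in[1,2]$ be their
durations. Put $T=\frac1b\sum_jT_j$ and divide $[0,T]$ into consecutive
intervals $J_j=[z_j,z_j+T_j/b]$. Concatenate the $\psi_j$ by setting
\[
\psi\Big(z_j+\frac xb\Big)\coloneqq\frac{j-1+\psi_j(x)}b,
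\qquad x\in[0,T_j].
\]
This is a parametrisation, and the $J_j$ are its cells of rank $1$. Put
$g=f\circ\psi$ and $q=q(f,\psi)$. The map $x\mapsto z_j+x/b$ carries
$f_j\circ\psi_j$ to $g|_{J_j}$, and the cells of rank $k$ of $\psi_j$ to the
cells of rank $k+1$ of $\psi$ inside $J_j$. Hence
$\frac1b\sum_jR_k(f_j,\psi_j)=R_{k+1}(f,\psi)$, and so
\[
\frac1b\sum_{j=1}^bW(f_j,\psi_j)=W(f,\psi)-q .
\]
Averaging (\ref{it:time}) over $j$, we find that $\psi$ has time to spare:
\begin{equation}\label{eq:spare}
T+\eta q\le1+\eta W(f,\psi).
\end{equation}

We spend this time on stretching. Let $\epsilon\coloneqq\eta q/2$, so that
$0\le\epsilon\le\eta$ by (\ref{eq:qWT}). We have $1/b\le|J_j|\le2/b$, and the
induction hypothesis with (\ref{eq:scaling}) gives
$E(g\one_{J_j})\le M|J_j|^{11/4}\le8Mb^{-11/4}$. Lemma \ref{lem:high} therefore
provides a $t\in[1,1+\epsilon]^b$ with
\begin{equation}\label{eq:high}
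\int_{\epsilon|\lambda|>2b^3}|\widehat{g^t}(\lambda)|^4|\lambda|^{1/4}
\,d\lambda\le2^{11}b^{-3/4}M=\frac M2 .
\end{equation}
We claim that $\psi^t$ is the required parametrisation.

Denote its duration by $T^*$. Since $T\le2$,
\[
T^*\le(1+\epsilon)T\le T+\eta q
\stackrel{(\ref{eq:spare})}{\le}1+\eta W(f,\psi)
\stackrel{(\ref{eq:monotone})}{\le}1+\eta W(f,\psi^t).
\]
This is (\ref{it:time}), and it gives $1\le T^*\le2$ by (\ref{eq:T}). The
cells of rank $1$ of $\psi^t$ have lengths in $[1/b,4/b]$, so their ratios
to $T^*$ lie in $[1/(2b),4/b]$. Inside the $j^{\text{th}}$ of them, the
function $g^t$ and the cells of $\psi^t$ are an affine copy of
$f_j\circ\psi_j$ and the cells of $\psi_j$. Hence $\psi^t$ is balanced and,
by (\ref{eq:scaling}), satisfies (\ref{it:energy}) for all cells of positive
rank.

It remains to check (\ref{it:energy}) for the cell $[0,T^*]$. The frequencies
missing from (\ref{eq:high}) are those with $q|\lambda|\le4b^3/\eta$. For
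them, lemma \ref{lem:low} and the trivial bound $|\widehat{g^t}|\le2$ give
$|\widehat{g^t}(\lambda)|\le C(1+|\lambda|)^{-1/3}$. As
$\frac43-\frac14>1$, we get
\[
\int_{\epsilon|\lambda|\le2b^3}|\widehat{g^t}(\lambda)|^4|\lambda|^{1/4}
\,d\lambda\le C_1,
\]
where $C_1$ depends only on $\eta$, and in particular not on $M$. Fix
$M\coloneqq\max\{2C_1,E(\one_{[0,1]})\}$. Then
$E(g^t)\le M\le M(T^*)^{11/4}$, and the induction is complete.
\end{proof}

\section{Uniform convergence}\label{sec:conv}

What is left is routine. We turn the bound on the energy into a pointwise
bound, and integrate the latter against the Dirichlet kernel.

\begin{lem}\label{lem:decay}
Let $f$ and $\psi$ be as in lemma \ref{lem:main} and let $g=f\circ\psi$. Then
\begin{equation}\label{eq:decay}
\bigg|\int_Jg(x)e^{-i\lambda x}\,dx\bigg|\le C|J|^{19/20}|\lambda|^{-1/20}
\qquad\forall\lambda\in\mathbb{R}\setminus\{0\}
\end{equation}
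for every interval $J$ in the domain of $\psi$.
\end{lem}

Note that (\ref{eq:decay}) is preserved, with the same constant, by affine
changes of the variable $x$.

\begin{proof}
Suppose first that $J$ is a cell. Rescaling $g|_J$ to $[0,1]$ gives a
function $h$ with $|h|\le1$ and $E(h)\le M$. Write
$|\widehat h(\lambda)|=2s$. The derivative of $\widehat h$ is bounded by $1$,
so $|\widehat h|\ge s$ on the interval of length $s$ which starts at
$\lambda$ and points away from $0$. Thus $s^5|\lambda|^{1/4}\le M$, that is,
$|\widehat h(\lambda)|\le2M^{1/5}|\lambda|^{-1/20}$. This is (\ref{eq:decay})
for cells.

Any other $J$ is, up to a null set, the disjoint union of the maximal cells
$K$ contained in it. The parent of such a $K$ has length at most $2b|J|$ and
has an endpoint of $J$ in its interior. The cells which have a given point in
their interior are nested, and their lengths drop by a factor of at least
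$16$ from each to the next. There are two endpoints, and each parent accounts
for at most $b$ of the $K$, so
\[
\sum_K|K|^{19/20}\le2b\sum_{m=0}^\infty\big(16^{-m}\cdot2b|J|\big)^{19/20}
\le C|J|^{19/20}.
\]
Summing (\ref{eq:decay}) over the cells $K$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:dirichlet}
Let $g\in C(\T)$ with $|g|\le1$ satisfy (\ref{eq:decay}) for all intervals
$J\subseteq[0,1]$. Then the Fourier partial sums $S_ng$ converge to $g$
uniformly.
\end{lem}

\begin{proof}
Fix $A\ge1$, let $n>2A$ and $\xi\in\T$, and put
\[
H(x)\coloneqq\int_0^x\big(g(\xi+y)-g(\xi)\big)\sin\big((2n+1)\pi y\big)\,dy,
\qquad|x|\le\tfrac12 .
\]
An arc of $\T$ consists of at most two subintervals of $[0,1]$, and the
constant function $g(\xi)$ also satisfies (\ref{eq:decay}). Hence
$|H(x)|\le C|x|^{19/20}n^{-1/20}$. Dirichlet's formula reads
\[
S_ng(\xi)-g(\xi)=\int_{-1/2}^{1/2}\frac{H'(x)}{\sin\pi x}\,dx .
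\]
The Dirichlet kernel is bounded by $3n$, so the range $|x|\le A/n$
contributes at most $6A\,\omega(A/n)$, where $\omega$ is the modulus of
continuity of $g$. Integrating by parts and using $|\sin\pi x|\ge2|x|$, we
see that the rest contributes at most
\[
Cn^{-1/20}\bigg(\Big(\frac An\Big)^{-1/20}
+\int_{A/n}^{1/2}x^{-21/20}\,dx\bigg)\le CA^{-1/20}.
\]
Neither bound depends on $\xi$, so
$\limsup_n\|S_ng-g\|_\infty\le CA^{-1/20}$. Now let $A\to\infty$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
We may assume $|f|\le1$. Take $\eta$ so small that $1/(1-\eta)\le L$. Let
$f_n$ be step functions converging uniformly to $f$ on $[0,1]$, let
$\psi_n:[0,T_n]\to[0,1]$ be given for them by lemma \ref{lem:main}, and put
$\phi_n(x)\coloneqq\psi_n(T_nx)$. By (\ref{eq:T}) the $\phi_n$ are
$L$-Lipschitz increasing homeomorphisms of $[0,1]$. By the Arzel\`a--Ascoli
theorem we may pass to a subsequence which converges uniformly to an
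$L$-Lipschitz function $\phi$ with $\phi(0)=0$ and $\phi(1)=1$.

Since $\psi_n$ is balanced, every closed interval of length
$2\cdot16^{-k}T_n$ in $[0,T_n]$ contains a cell of rank $k$. So $\phi_n$, and
hence also $\phi$, increases by at least $b^{-k}$ over every interval of
length $2\cdot16^{-k}$ in $[0,1]$. Thus $\phi$ is strictly increasing and
defines a homeomorphism of $\T$.

By lemma \ref{lem:decay} the functions $f_n\circ\phi_n$ satisfy
(\ref{eq:decay}) for all $J\subseteq[0,1]$, with a constant independent of
$n$. They converge uniformly to $f\circ\phi$, which therefore satisfies
(\ref{eq:decay}) as well. By lemma \ref{lem:dirichlet} the Fourier series of
$f\circ\phi$ converges uniformly. This proves the first clause of the
theorem, and with it theorem \ref{thm:KO}.

For the second clause we may assume $p>1$. Take $\eta$ so small that also
$(1+\eta)^{p-1}(1+4p\eta)\le2$. We claim that each parametrisation
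$\psi:[0,T]\to[0,1]$ produced by the induction of lemma \ref{lem:main}
satisfies
\begin{equation}\label{eq:inverse}
N(\psi)\coloneqq\int_0^1\big((\psi^{-1})'\big)^p\le1+2p(T-1).
\end{equation}
By (\ref{eq:T}), this implies $N(\psi)\le1+4p\eta$. The claim holds for the
identity. In the induction step, with the notation used there, we have
$t_j^p-1\le p(1+\eta)^{p-1}(t_j-1)$, and so
\[
t_j^pN(\psi_j)\le N(\psi_j)+2p(t_j-1)\le1+2p(t_jT_j-1).
\]
Averaging over $j$ gives $N(\psi^t)\le1+2p(T^*-1)$, which proves
(\ref{eq:inverse}). Consequently the derivatives of
$\phi_n^{-1}=\psi_n^{-1}/T_n$ are bounded in $L^p$, and a subsequence of them
converges weakly to some $w\in L^p$. Since $\phi_n^{-1}\to\phi^{-1}$
pointwise, $\phi^{-1}(y)=\int_0^yw$ for all $y$, as required.
\end{proof}

\end{document}
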